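# Multiscaling of spin correlations in the two-dimensional random-bond Potts model at large $q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moments of the critical spin-spin correlation function of the two-dimensional random-bond Potts model are expected to decay with different exponents. The evidence comes from expansions around $q=2$ and from numerical work. We prove multiscaling on the square lattice for every $q$ above an absolute constant and every self-dual distribution of independent couplings, however weak the disorder. The scaling dimension of the typical correlation is at least $c\ln q$, while that of the average correlation is bounded uniformly in $q$. The dimensions of high moments are smaller than the average one by a power of $q$. The proof combines crossing estimates for fractional moments with a scale-by-scale form of the Imry–Wortis argument. Neither replicas nor conformal invariance are assumed.

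## 1 Introduction

Bond randomness changes a continuous transition when the specific heat exponent of the pure system is positive [1], and in two dimensions it removes the latent heat of a first-order transition [2,3]. The resulting critical points are believed to have a property with no counterpart in pure systems: the correlation function is so broadly distributed that each of its moments has its own exponent. This property, called multiscaling, is central to the review of the random Potts model by Berche and Chatelain [4].

The model is defined on $\mathbb Z^2$ by
$$-\beta\mathcal H=\sum_{e=(ij)}K_e\,\delta_{\sigma_i,\sigma_j},\qquad e^{K_e}-1=\sqrt q\,e^{y_e}.$$
The real variables $y_e$ are independent, with a common law which is **even and not concentrated at zero**. Evenness is the self-duality condition [5]. It covers the binary and continuous self-dual distributions of Ref. [4]. We write $\mathbb P$ for the law of the disorder and use an overline for averages.

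The correlation function between the origin and the site $(L,0)$ of the infinite lattice is
$$G(L)=\frac{q\langle\delta_{\sigma_0,\sigma_{(L,0)}}\rangle-1}{q-1}.$$
Without assuming that limits exist, we define the typical dimension and the dimensions of the moments of order $p>0$ by
$$x_0=\liminf_{L\to\infty}\frac{-\overline{\ln G(L)}}{2\ln L},\qquad x_p=\limsup_{L\to\infty}\frac{-\ln\overline{G(L)^p}}{2p\ln L}.$$
Under simple scaling they would all coincide. Earlier work is of three kinds.

i) *Perturbative expansions.* The dependence of $x_p$ on $p$ was found by Ludwig [6] to first order in $q-2$, and computed to the next order in Refs. [7,8]. These replica calculations do not reach $q>4$.

ii) *Numerical studies.* Multiscaling has been observed on both sides of $q=4$ [9,10,11]. Jacobsen and Picco [12] found that $x_1$ appears to saturate near $0.19$ at large $q$. If $q\to\infty$ is taken before $L\to\infty$, the model becomes an optimisation problem [13].

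iii) *Rigorous results.* Building on Ref. [3], Chayes and Shtengel [14] obtained vanishing magnetisation and divergent susceptibility at self-dual points. Su and Sun [15] determined the length at which weak disorder rounds the transition for $q>4$, and proved a crossing estimate at that one scale. Avérous and Mahfouf [16] treated disorder which vanishes with the system size. For $q=2$ and weak disorder, Ref. [17] derives logarithmic growth of $\overline{G^2}/\overline G^{\,2}$ from stated assumptions on the pure model. None of these results separates two exponents.

Our result is the following.

**Theorem.** *There are absolute constants $q_0,c,C>0$ with the following property. For every $q\ge q_0$ and every distribution as above, there are $a>0$ and $L_0$ such that, for all $L\ge L_0$,*
$$\mathbb P\big[G(L)\le L^{-c\ln q}\big]\ge c,\tag{1}$$
$$\mathbb P\Big[G(L)\ge a\,\big(\overline{G(L)}\big)^{q^{-c}}\Big]\ge L^{-C}.\tag{2}$$
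*Consequently, with other absolute constants,*
$$x_0\ge c\ln q,\qquad x_1\le C,\qquad x_p\le\frac Cp+q^{-c}x_1\quad(p>0).\tag{3}$$
*In particular $x_0>x_1$ when $q$ is large enough.*

The proof sorts the length scales into two classes. At an *active* scale, a long open path is not too unlikely under free boundary conditions. Such paths can be closed into a ring, which gains a factor $q$. By duality this gives a barrier of height proportional to $\ln q$ against correlations. At a *quiet* scale the system resembles one at a first-order transition. Free energy fluctuations grow geometrically along a sequence of quiet scales, and produce one barrier high enough to account for the whole sequence.

Section 2 contains two inequalities for the random cluster representation, and section 3 the crossing estimates. The barriers are constructed in section 4 and the theorem is deduced in section 5.

## 2 Random cluster representation

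### 2.1 Boundary conditions and duality

For a finite set of edges $D$ and $b\in\{0,1\}$, let
$$\phi^b_D(\omega)=\frac1{Z^b_D}\,q^{k^b(\omega)}\prod_{e\in D}(\sqrt q\,e^{y_e})^{\omega_e},\qquad \omega\in\{0,1\}^D .$$
Here $k^b$ counts the clusters meeting $D$ when all other edges are closed ($b=0$, free) or open ($b=1$, wired). The two boundaries of an annulus are therefore wired separately.

We use the following standard facts [18]. These measures satisfy the FKG lattice condition and increase stochastically with $y$. Given the edges outside $D$, the measure of a larger domain lies stochastically between $\phi^0_D$ and $\phi^1_D$. Increasing functions of independent variables are positively correlated (Harris' inequality).

We also need the rounding theorem [3], in the form of Theorem 3.1 of Ref. [15]. For $q>1$ and any non-constant law of the $y_e$, the averaged difference between the wired and free probabilities that the central edge of a box is open tends to zero as the box grows. The two infinite-volume measures are ordered and thus have equal marginals, so they coincide almost surely. We call this measure $\phi$. Then
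$$G(L)=\phi\big(0\leftrightarrow(L,0)\big),$$
which also defines $G$ for non-integer $q$.

Distances are measured in the maximum norm. Let $\Lambda_r$ be the set of edges whose midpoint is within distance $r$ of $o=(\frac14,\frac14)$, and let $A_r=\Lambda_{2r}\setminus\Lambda_r$. A *box* is a lattice translate of some $\Lambda_r$, and the subscript $\Lambda_r$ is shortened to $r$. The point reflection through $o$ preserves $\Lambda_r$ and $A_r$ and maps the lattice onto its dual. Combined with $y\to-y$, it exchanges open with dual-open paths and $\phi^0$ with $\phi^1$, and it preserves $\mathbb P$.

A *scale* is a number $r=2^k$ with $k\ge11$. We consider two events and their dual versions $T_r^*$, $O_r^*$:

i) $T_r$: the box $\Lambda_{3r/2}$ contains an open path of diameter at least $r/4$;

ii) $O_r$: the annulus $A_r$ contains an open circuit around $o$.

By planarity, at least one of $T_r$ and $T_r^*$ occurs, and
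$$T_r^c\subset O_r^*,\qquad (T_r^*)^c\subset O_r.\tag{4}$$
Let $\mu$ be a random cluster measure on a domain containing $\Lambda_{2r}$, with any boundary condition. Conditioning on the outermost circuit gives, for every increasing function $f$ of the edges of $\Lambda_r$,
$$\mu(f\mid O_r)\ge\phi^1_{2r}(f),\qquad \mu(f\mid O_r^*)\le\phi^0_{2r}(f).\tag{5}$$

### 2.2 The gain from closing a circuit

Wiring two boundaries together instead of separately changes the odds of connecting them by a factor $q$. This familiar fact (see e.g. Ref. [19]) has the following dual form.

**Lemma 1.** *Let $U_i\subset A_r$ be boxes, and let $E_i$ be increasing events on $U_i$ with $\bigcap_iE_i\subset O_r$. Then*
$$\phi^0_{A_r}(O_r^c)\le\Big(q\prod_i\phi^0_{U_i}(E_i)\Big)^{-1}.$$

*Proof.* Up to single-edge factors, $\phi^0_{A_r}(\omega)$ is proportional to $q^{\dim\mathcal C(\omega)}$, where $\mathcal C(\omega)$ is the cycle space of $\omega$ modulo 2. The cycles with even winding around $o$ form a subspace $\mathcal C_0(\omega)$ of codimension $\mathbf 1_{O_r}$. We have
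$$\mathcal C_0(\omega)\cap\mathcal C_0(\omega')=\mathcal C_0(\omega\wedge\omega'),\qquad \mathcal C_0(\omega)+\mathcal C_0(\omega')\subset\mathcal C_0(\omega\vee\omega').$$
Hence the probability measure $\psi\propto q^{-\mathbf 1_{O_r}}\phi^0_{A_r}$ satisfies the FKG lattice condition. Conditioned on all edges outside $U_i$ being closed, it equals $\phi^0_{U_i}$. Therefore
$$\psi(O_r)\ge\prod_i\psi(E_i)\ge\prod_i\phi^0_{U_i}(E_i).$$
Finally, $\phi^0_{A_r}(O_r^c)/\phi^0_{A_r}(O_r)=\psi(O_r^c)/(q\,\psi(O_r))$. ∎

### 2.3 Response to a local change of the couplings

As in Refs. [3,20], we follow the free energy difference $\Phi_R=\ln(Z^1_R/Z^0_R)$. It increases with $y$, since
$$\partial\Phi_R/\partial y_e=\phi^1_R(\omega_e)-\phi^0_R(\omega_e).\tag{6}$$

**Lemma 2.** *Let $y\le y'$ differ only in $\Lambda_r$, and let $\Delta$ denote the increment from $y$ to $y'$. For $R\ge2r$, and for $\mu$ as in (5) or $\mu=\phi$,*
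$$\Delta\Phi_R\ge\Delta\Phi_{2r}+\ln\phi^1_{R,y}(O_r)+\ln\phi^0_{R,y'}(O_r^*),\tag{7}$$
$$\mu_y(O_r)\,\mu_{y'}(O_r^*)\le e^{-\Delta\Phi_{2r}}.\tag{8}$$
*Inequality (7) also holds when the small box is translated inside $\Lambda_R$.*

*Proof.* The function $f=\exp\sum_e(y'_e-y_e)\omega_e$ is increasing. If $Z$ is the partition function of $\mu$, then
$$e^{\Delta\ln Z}=\mu_y(f),\qquad \mu_{y'}(O_r^*)\,e^{\Delta\ln Z}=\mu_y(f\mathbf 1_{O_r^*}).$$
By (5),
$$\Delta\ln Z^1_{2r}+\ln\mu_y(O_r)\le\Delta\ln Z\le\Delta\ln Z^0_{2r}-\ln\mu_{y'}(O_r^*).$$
The left inequality for $\phi^1_R$ and the right one for $\phi^0_R$ give (7). Both together, for the same $\mu$, give (8), which passes to infinite volume. ∎

## 3 Crossing estimates for fractional moments

### 3.1 Capacities

We must compare thermal probabilities which are exponentially close to 0 or 1, and ordinary disorder averages cannot resolve these. For $w\ge1$ we therefore average one of the functions
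$$g_w(s)=s^{1/w},\qquad g^*_w(s)=1-(1-s)^{1/w}.$$
Both satisfy $g(st)\ge g(s)g(t)$. Indeed, the binomial series shows that $g_w^*(s)$ is the expectation of $s^N$ for a random integer $N\ge1$, and $s^N$ and $t^N$ are positively correlated.

Call *capacity* a monotone map $\nu$ from increasing local events to $[0,1]$ which is invariant under the lattice symmetries and satisfies
$$\nu(A\cap B)\ge\nu(A)\nu(B),\qquad 1-\nu(A\cup B)\ge(1-\nu(A))(1-\nu(B)).\tag{9}$$
By the FKG and Harris inequalities, $\nu(A)=\overline{g(\phi(A))}$ is a capacity for $g=g_w$ and for $g=g_w^*$. If $\nu$ is a capacity, then $\nu^*(A)=1-\nu(A^c)$ is one for the dual configuration.

### 3.2 From short to long crossings

Let $H_m$ and $S_m$ be the events of an open left-right crossing of $[-3m,3m]\times[-m,m]$ and of $[-m,m]\times[-3m,3m]$ respectively.

**Proposition 3.** *For every capacity, every scale $r$ and every power of two $m\ge2^7$,*
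$$\nu(H_m)\ge(\nu(T_r)/2)^C,$$
*where $C$ depends only on $m/r$.*

For probability measures this is the Russo–Seymour–Welsh theorem of Köhler-Schindler and Tassion [21], and the geometric scheme below is theirs. We give it in full because $\nu$ is not additive. Crossing estimates for passage times, which are similar in spirit, appear in Ref. [22].

*Proof.* The letter $f$ stands for a composition of boundedly many maps $x\mapsto x^2$ and $x\mapsto1-\sqrt{1-x}$, and may change from line to line. Such maps satisfy $(x/2)^C\le f(x)\le x$, and $\bar f(x)=1-f^{-1}(1-x)$ is of the same kind. By (9), a bounded intersection has capacity at least $f$ of the smallest capacity of its members. Likewise, some member of a bounded union has capacity at least $f$ of the capacity of the union.

Paths are regarded as plane curves, so that each step applies to $\nu^*$ as well. Put $h(m)=\nu(H_m)$ and $s(m)=\nu(S_m)$. Their dual counterparts are $h^*=1-s$ and $s^*=1-h$.

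A path of diameter at least $3.1m$, in a region of size $O(m)$, crosses one of boundedly many annuli of radii $m$ and $3m$. It then realises an image of $S_m$, so
$$s(m)\ge f\big(\nu(\text{such an open path exists})\big).\tag{10}$$

i) *Arms and bridges.* In $[-m-t,m+t]\times[-m,m]$, with $t\le m$ and $m/t$ bounded, call $[-t,t]\times\{\pm m\}$ the targets. An *arm* joins the two targets. A *bridge* joins the two remaining boundary arcs. We claim that
$$h(m)\ge f(\nu(\text{bridge})),\qquad \nu(\text{arm})\ge f(s(m)).\tag{11}$$

A bridge either joins the two vertical sides, or realises one of four images of the event $E$ that the left arc is joined to $[t,m+t]\times\{-m\}$. Crossings of the first kind are glued into $H_m$ by vertical crossings of squares, whose capacity is at least as large.

The event $E$ and its mirror image together give an arch with one foot on each side of the lower target. Intersect the horizontal translates of this arch event by the multiples of $t$ in $[-3m,3m]$. The feet of distinct components of the union of arches span intervals which are nested or disjoint. These intervals cover $[-3m,3m]$, so one of them contains it and $H_m$ occurs. This proves the first inequality. The second is its dual, because an arm exists exactly when there is no dual bridge.

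ii) *Walls.* Let $m_k=16^km_0$, with $m_0\in\{2^7,\dots,2^{10}\}$. A *$k$-path* is a curve with the shape of an arm for $m=m_k$ and $t=m_k/16$. Let $D_k=[-m-3t,m+3t]\times[-m,m]$. For odd $k$, both objects, and the words left and right, are rotated by a right angle. For $i<k$, define

- $v(k,i)$, the capacity of the event that an open $i$-path is connected in $D_k$ to the left side of $D_k$ (a *wall*);
- $e(k,i)$, the capacity of the increasing event that some open $k$-path contains no $i$-path.

We establish four inequalities:
$$v(k+1,k)\ge f(s(m_{k+1})),\tag{12}$$
$$\max\{v(k+1,i),e(k,i)\}\ge f(v(k+1,k)),\tag{13}$$
$$h(m_k)\ge f\big(v(k,i)^2e(k,i)\big),\tag{14}$$
$$h(m_k)\ge f\big(v(k,i)^2h(m_i)\big).\tag{15}$$

For (12), take $k$-paths horizontal, with $m=m_k$ and $t=m/16$. Then $D_{k+1}=[-19m,19m]\times[-16m,16m]$. Require two horizontal arms with parameters $(m,t/4)$, shifted vertically by $\pm t/2$. Both are $k$-paths. Require also a horizontal arm with parameters $(10m,t/8)$, running from abscissa $-19m$ to abscissa $m$. It ends between the first two arms. It therefore meets one of them, or runs between them and contains a $k$-path. In either case there is a wall, and (12) follows from (10) and (11).

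For (13), the $k$-path of a wall either contains an $i$-path or does not.

For (14), take a left wall, a right wall and an open $k$-path $\pi$ containing no $i$-path. In the rectangle of the $i$-paths, $\pi$ does not join the targets. Some curve avoiding $\pi$ therefore joins the other two arcs, and this curve meets both walls. Since $\pi$ crosses $D_k$ from top to bottom, it must meet a wall. A lateral side of $D_k$ is then connected to the lower target, which gives a bridge translated by $\pm2t$. Now apply (11).

For (15), a suitably oriented copy of $H_{m_i}$ meets every $i$-path, and so joins the two walls into a bridge.

iii) *Descent in scale.* There is a fixed map $f_0$ of the above kind such that
$$h(m_l)\ge x\ \text{ and }\ s(m_j)\ge x\ \ (l<j\le k)\quad\Longrightarrow\quad h(m_k)\ge f_0(x).\tag{16}$$
Indeed, use one map $f$ in (12)–(15), and put $x'=f(f(x))$ and $x''=f(x'^3)\le x$. Let $i\in[l,k]$ be the largest index with $h(m_i)\ge x''$. We may assume $i<k$. By (12), $v(i+1,i)\ge x'$. If $v(j,i)\ge x'$ for some $i<j<k$, then (14) and the choice of $i$ force $e(j,i)<x'$. Hence $v(j+1,i)\ge x'$ by (12) and (13). By induction $v(k,i)\ge x'$, and (15) gives (16).

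iv) *Conclusion.* Suppose $s(m_k)>0$ and set $x=\frac12\bar f_0(s(m_k))$. Let $l\le k$ be the largest index for which $h(m_l)\ge x$ or $s(m_l)\le x$. If $s(m_l)\le x$, then (16) for $\nu^*$ gives $1-s(m_k)\ge f_0(1-x)$, contrary to the choice of $x$. Thus $h(m_l)\ge x$, and (16) gives $h(m_k)\ge f_0(x)$.

If there is no such index, then $s(m_j)>x$ for all $j\le k$. At the bounded size $m_0$ we have $h(m_0)\ge f(x)$, by comparing both crossings with the event that a single edge is open. So (16) applies with $f(x)$ in place of $x$.

In all cases $h(m_k)\ge(s(m_k)/2)^C$. We apply this and (10) with $m_k=\min(m,r/16)$, and glue long crossings up to size $m$. ∎

### 3.3 Finite boxes

**Lemma 4.** *Let $g$ be $g_w$ or $g_w^*$, let $K\ge4$, and suppose that $\overline{g(\phi^0_{Kr}(T_r))}\ge x>0$. For every scale $R\ge CKr\ln(2/x)$, there are boxes $U_i\subset A_R$ and events $E_i$ as in Lemma 1 such that*
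$$\overline{\prod_ig\big(\phi^0_{U_i}(E_i)\big)}\ge(x/2)^{CR/r}.$$
*The constant $C$ is absolute.*

*Proof.* Let $\lambda\ge1$, and let $N$ be an even integer close to $C'\lambda Kr$. Mark each vertex independently with probability $\lambda/N^2$. For each marked $z$, delete the edges leaving $z+[-N,N]^2$. Let $\tilde\phi$ be the infinite-volume free measure of the remaining graph. It is monotone in the couplings and in the marks, so the average $\nu$ of $g(\tilde\phi(\cdot))$ over both is a capacity.

Only $O(NKr)$ possible marks affect $\Lambda_{Kr}$. For $C'$ large, this box is intact with probability at least $\frac12$, so that $\nu(T_r)\ge x/2$. Proposition 3 gives $\nu(H_r)\ge x':=(x/2)^{C''}$.

Except with probability at most $e^{-\lambda}$, some vertex of $[-N/2,N/2]^2$ is marked, and then $\tilde\phi(H_r)\le\phi^0_{2N}(H_r)$. Choosing $\lambda=\ln(2/x')$, we obtain
$$\overline{g(\phi^0_{2N}(H_r))}\ge x'/2,$$
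and the same bound for the rotated event.

A circuit along the square of radius $3R/2$ is produced by $O(R/r)$ translates of these two events. The corresponding translates of $\Lambda_{2N}$ lie in $A_R$. Harris' inequality concludes the proof. ∎

Let $X_r$ be the intersection of $O_r$ with the open left-right crossing of $[0,5r]\times[-r/2,r/2]$. It is produced by boundedly many images of $H_{r/8}$. Proposition 3 therefore holds with $X_{r'}$ in place of $H_m$, with $C$ depending on $r'/r$.

Self-duality gives $\overline{\phi(T_r)}\ge\frac12$. Taking $w=1$, we find an absolute constant $c_0\in(0,\frac12]$ such that, at every scale,
$$\mathbb P[\phi(O_r)\ge c_0]\ge c_0.\tag{17}$$

## 4 Construction of the barriers

### 4.1 Active and quiet scales

Set $\delta=c_0/8$ and $w_0=\varepsilon\ln q$. We shall fix $\eta>0$ small, then $\varepsilon>0$ small, then $q_0$ large. None of these choices depends on the disorder. Up to section 4.3, the constants $C$ do not depend on $\eta$ or $\varepsilon$.

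A scale $r$ is *active* if
$$\mathbb P\big[\phi^0_{4r}(T_r)\ge e^{-w_0}\big]\ge\eta,$$
and *quiet* otherwise. This is a disordered, scale-by-scale analogue of the dichotomy of Ref. [23].

Let $r$ be active. Lemma 4 applies with $g=g_{w_0}$ and $x=\eta/e$. For $R\ge Cr\ln(1/\eta)$ and $u=\eta^{CR/r}$, it shows that $\prod_i\phi^0_{U_i}(E_i)^{1/w_0}$ has mean at least $2u$. This quantity is therefore at least $u$ with probability at least $u$. By Lemma 1,
$$\mathbb P\big[\phi^0_{A_R}(O_R^c)\le q^{-1}u^{-w_0}\big]\ge u.\tag{18}$$

We use (18) for two ratios $R/r$ only. The first, $M_1\ge4$, is the smallest admissible power of two. The corresponding value of $u$ satisfies
$$u_1\ge\exp(-C\ln^2(1/\eta)).$$
The second, $M_2\ge M_1$, is fixed in section 4.4 and depends only on $\eta$. We choose $\varepsilon$ so that $q^{-1}u^{-w_0}\le q^{-1/2}$ for both ratios. In particular, if $r$ is active and $R=M_1r$, the increasing event
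$$\Gamma_R=\{y:\ \phi^0_{A_R}(O_R)\ge\tfrac12\}$$
has probability at least $u_1$.

At quiet scales, the influence of the boundary penetrates inwards.

**Lemma 5.** *Suppose that the $j$ scales $r,2r,\dots,R/2$ are quiet and that $z+\Lambda_{2r}\subset\Lambda_R$. Then each of the inequalities*
$$\phi^0_R(z+T_r)\le je^{-w_0},\qquad \phi^1_R(z+T_r^*)\le je^{-w_0}$$
*fails with probability at most $j\eta$.*

*Proof.* For scales $r'\le R/4$, (4) and (5) give
$$\phi^0_{2R}(T_{r'})\le\phi^0_{2R}(T_{2r'})+\phi^0_{4r'}(T_{r'}).$$
Thus $\phi^0_{2R}(T_r)$ is at most the sum of $\phi^0_{4r'}(T_{r'})$ over the $j$ scales. Translate by $z$ and use $\Lambda_R\subset z+\Lambda_{2R}$. The second statement is dual to the first. ∎

### 4.2 Growth of free energy fluctuations

At a first-order transition, bond disorder acts as a random field between the two phases [2,9]. We measure its strength by coupling two nearly typical samples, as in Chatterjee's method for lower bounds on fluctuations [24].

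We say that $\mathcal F(r,w)$ holds if there is a random pair of environments $y^-\le y^+$ on $\Lambda_{2r}$, equal outside $\Lambda_r$, such that

i) each of $y^\pm$ has a density with respect to $\mathbb P$ whose variance is at most $\delta^2$;

ii) with probability at least $1-\delta$ the pair is *successful*, meaning that $\Phi_{2r}(y^+)-\Phi_{2r}(y^-)\ge w$.

By i), probabilities computed for $y^\pm$ differ from those under $\mathbb P$ by at most $\delta$.

**Lemma 6.** *There is a power of two $M_0$, depending only on $\eta$, with the following property. If $r_0$ is active and $2r_0,\dots,M_0r_0$ are quiet, then $\mathcal F(M_0r_0,w_0/2)$ holds.*

*Proof.* Let $r=M_1r_0$. Let $R=M_0r_0$ be the smallest scale such that $\Lambda_R$ is tiled by at least $1/(u_1\delta^2)$ translates $z+\Lambda_{2r}$.

Draw $y^-$ from $\mathbb P$, and independently choose a uniform tile. By Harris' inequality and Strassen's theorem, the couplings in $z+A_r$ can be raised so as to give $y^+$ the law $\mathbb P[\,\cdot\mid z+\Gamma_r]$. After averaging over $z$, the density of $y^+$ is a mean of independent variables of variance at most $1/u_1$. This gives i).

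Write $e^{\Phi_{2R}}=\phi^0_{2R}(\rho)$, where $\rho=q^{k^1-k^0}$. The function $\rho$ is increasing and depends only on the connections between boundary vertices. Define
$$e^{\Psi}=\phi^0_{2R}(\rho\mid\text{all edges of }z+\Lambda_r\text{ are open}),$$
which increases with $y$.

In the environment $y^+$, the event $z+O_r$ has probability at least $\frac12$. Given its innermost circuit, opening all interior edges changes neither $\rho$ nor the law of the exterior. Hence
$$\Phi_{2R}(y^+)\ge\Psi(y^+)-\ln2\ge\Psi(y^-)-\ln2 .$$

The event $B=z+T_{r/2}$ depends only on $z+\Lambda_r$. In the environment $y^-$ we therefore have
$$e^{\Psi-\Phi_{2R}}\ge\frac{\phi^0_{2R}(\rho\mid B)}{\phi^0_{2R}(\rho)}=\frac{\phi^1_{2R}(B)}{\phi^0_{2R}(B)}.$$
Apply Lemma 5 with $j=\log_2(4R/r)\le C\ln^2(1/\eta)$, recalling that $B^c\subset z+T^*_{r/2}$. With probability at least $1-2j\eta$, the last ratio is at least $e^{w_0}/(2j)$. We take $\eta$ so small that $2j\eta\le\delta$. For large $q$, the increment of $\Phi_{2R}$ is then at least $w_0-\ln(4j)\ge w_0/2$. ∎

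**Lemma 7.** *If $r,\dots,16r$ are quiet and $w\ge5$, then $\mathcal F(r,w)$ implies $\mathcal F(16r,2w)$.*

*Proof.* Tile $\Lambda_{16r}$ by 64 translates of $\Lambda_{2r}$, split into four groups of 16. Select one uniform tile in each group, independently, and place independent copies of the given pair in the selected tiles. Elsewhere in $\Lambda_{32r}$, use a common sample of $\mathbb P$. The resulting densities have second moment at most $(1+\delta^2/16)^4\le1+\delta^2$.

Call a selected tile $z+\Lambda_{2r}$ *clean* if
$$\phi^1_{32r,y^-}(z+T_r^*)\le\tfrac18,\qquad\phi^0_{32r,y^+}(z+T_r)\le\tfrac18.\tag{19}$$
These bounds then hold in every environment between $y^-$ and $y^+$.

Given the selection, the densities have second moment at most $(1+\delta^2)^4\le2$. By Lemma 5 and the Cauchy–Schwarz inequality, all four tiles are clean except with probability $8\sqrt{10\eta}$, which we require to be at most $\delta/2$. At least three copies are successful except with probability $6\delta^2\le\delta/2$.

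When both events occur, switch the four tiles from $y^-$ to $y^+$ one at a time. No step decreases $\Phi_{32r}$. By (4), (7) and (19), each successful tile increases it by at least $w-2\ln2$. The total is at least $3(w-2\ln 2)\ge2w$. ∎

### 4.3 Arbitrarily weak disorder

Lemma 6 starts from an active scale. If there is none, the fluctuations must be built up from single bonds. The additive loss in (7) is then too large, and we replace it by a multiplicative one.

**Lemma 8.** *If all scales are quiet, then $\mathcal F(r,w_0)$ holds for some scale $r$.*

*Proof.* Choose a scale $r_0$ with $|\Lambda_{r_0}|\,\mathbb P[y_e>0]\ge\delta^{-2}$. Pick a uniform edge $e\in\Lambda_{r_0}$ and set $y_e^\pm=\pm Y$, where $Y$ has the law of $y_e$ conditioned to be positive. Use a common sample on the rest of $\Lambda_{2r_0}$. This pair satisfies i). For $\theta>0$ small, with probability at least $1-\delta$, we have $Y\ge\theta$ and $|y^\pm|\le1/\theta$ throughout $\Lambda_{2r_0}$. We take this as the definition of success at the initial level.

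Iterate the construction of Lemma 7 $n$ times. The same probability estimates show that, with probability at least $1-\delta$, the selected tiles contain a ternary tree of depth $n$ whose tiles are clean and whose $3^n$ leaves are successful.

Fix a branch $Q_0\subset\dots\subset Q_n$ of this tree and an environment between $y^-$ and $y^+$. Couple $\omega^0\le\omega^1$, with laws $\phi^0_{Q_n}$ and $\phi^1_{Q_n}$, by revealing the edges one at a time, from $Q_n\setminus Q_{n-1}$ inwards.

For $0<i<n$, let $B_i$ be the event that $\omega^1$ realises $O$ and $\omega^0$ realises $O^*$ in the annulus of $Q_i$. This annulus lies outside $Q_{i-1}$. Let $B_0$ be the event that, in $Q_0$, $\omega^1\notin T^*$ and $\omega^0\notin T$. Write $b_i$ for the probability of $B_i\cap\dots\cap B_{n-1}$, with $b_n=b_{n+1}=1$.

Given the edges outside $Q_{i+1}$, (4), (5) and (19) bound the probability of $B_{i+1}\setminus B_i$ by $\frac14$. For $i=n-1$, with $B_n$ the certain event, this follows directly from (4) and (19). As in the Lovász local lemma, we obtain
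$$b_i\ge b_{i+1}-\tfrac14b_{i+2}.$$
Downward induction gives $b_i\ge b_{i+1}/2$, and so $b_0\ge2^{-n}$.

Let $d(e')=\phi^1_{Q_n}(\omega_{e'})-\phi^0_{Q_n}(\omega_{e'})$. On $B_0$ the two configurations differ in the central box of radius $3r_0/2$ of $Q_0$. Some edge $e'$ of that box therefore has $d(e')\ge2^{-n}/|Q_0|$. Let $e$ be the modified edge of $Q_0$. Conditioning on $\omega_{e'}$ and comparing boundary conditions gives
$$d(e)\ge d(e')\big[\phi^0_{Q_n}(\omega_e\mid\omega_{e'}=1)-\phi^0_{Q_n}(\omega_e\mid\omega_{e'}=0)\big].$$

The bracket is bounded below by some $\gamma(q,\theta,r_0)>0$. To see this for $e\ne e'$, note that the conditional probability that $e$ is open, given all other edges, is increasing in those edges. The bracket is thus at least the mean, given $\omega_{e'}=0$, of its increment on opening $e'$. This increment is strictly positive when the rest of a fixed cycle through $e$ and $e'$, in the interior of $Q_0$, is open and all other edges of $Q_0$ are closed. The couplings in $Q_0$ are bounded, so both the increment and the probability of this configuration are bounded below.

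Integrating (6) along the segment from $y^-$ to $y^+$ and summing over the leaves, we find
$$\Delta\Phi\ge\frac{2\theta\gamma}{|Q_0|}\Big(\frac32\Big)^n.$$
This exceeds $w_0$ for large $n$. ∎

### 4.4 Height of the barriers

From now on the constants may depend on $\eta$ and $\varepsilon$, which are absolute. Call an index $k$ active if $2^k$ is active. Let $2^{k_1}$ be the first active scale, or the scale given by Lemma 8 if there is none. For $k>k_1$, let $k'$ be the largest index below $k$ which is active or equal to $k_1$, and put
$$\ell_k=k-k',\qquad W_k=2^{\ell_k/4}\ln q .$$

**Proposition 9.** *For every $k>k_1$,*
$$\mathbb P\big[\phi(X_{2^k}^c)\le e^{-cW_k}\big]\ge c.\tag{20}$$
*If moreover $k$ is active and $R=M_22^k$, then*
$$\mathbb P\big[\phi^0_{A_R}(O_R^c)\le e^{-cW_k}\big]\ge c.\tag{21}$$

*Proof.* For a random $s\in[0,1]$ we have the elementary implications
$$\mathbb P[1-s\le e^{-w/2}]\ge x\ \Rightarrow\ \overline{g_w^*(s)}\ge\frac x3,\qquad \overline{g_w^*(s)}\ge x\ \Rightarrow\ \mathbb P[1-s\le e^{-xw/2}]\ge\frac x2.\tag{22}$$

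Suppose first that $k'$ is active and $2^{\ell_k}\le M_0$. Then $W_k\le C\ln q$, so (21) follows from (18). For $R'=M_12^{k'}$, the inclusion $O_{R'}\subset T_{2R'}$ and (18) give $\phi(T_{2R'}^c)\le q^{-1/2}$ with probability at least $u_1$. The ratio $R'/2^k$ is bounded above and below. Proposition 3 and (22), with $w=\ln q$, yield (20).

In every other case, Lemmas 6–8 give $\mathcal F(r,w)$ for some scale $r\in[2^{k-4},2^{k-1}]$ and some $w\ge\max(w_0/2,cW_k)$. Extend $y^\pm$ outside $\Lambda_{2r}$ by a common independent sample. By (17), with probability at least $c_0-2\delta$, the pair is successful and $\phi_{y^-}(O_r)\ge c_0$. On this event, (4) and (8) give
$$\phi_{y^+}(T_r^c)\le e^{-w}/c_0\le e^{-w/2}.$$
Under $\mathbb P$, the bound $\phi(T_r^c)\le e^{-w/2}$ thus has probability at least $c_0-3\delta\ge c_0/2$. Proposition 3 and (22) again yield (20).

If $k$ is active, this argument can be repeated in finite volume. Let $R_1=M_12^k$ and $\mu=\phi^0_{2R_1}$. Condition on $\Gamma_{R_1}$, which involves only couplings outside $\Lambda_{2r}$. By (5), on this event,
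$$\mu(O_r)\ge\tfrac12\phi^1_{2R_1}(O_r)\ge\tfrac12\phi(O_r).$$
By Harris' inequality, (17) remains true under the conditioning. Applying (8) to $\mu$ as above, with $2e^{-w}/c_0\le e^{-w/2}$, we obtain
$$\mathbb P\big[\phi^0_{2R_1}(T_r^c)\le e^{-w/2}\big]\ge c_0u_1/2 .$$
Lemma 4 now applies with $g=g_w^*$, $x=c_0u_1/6$ and $K\le32M_1$. We fix $M_2$ large enough for its hypothesis. This choice depends only on $\eta$, as announced. By FKG,
$$g^*_w\big(\phi^0_{A_R}(O_R)\big)\ge\prod_ig^*_w\big(\phi^0_{U_i}(E_i)\big),$$
so (21) follows from (22). ∎

## 5 Distribution of the correlation function

### 5.1 Typical correlations

Let $n$ be the largest integer with $4M_22^n\le L$, and let $\mathcal A$ be the set of active indices in $(k_1,n]$. The annuli $A_{R_k}$, with $R_k=M_22^k$, are disjoint, and a dual circuit in any of them separates the two spins. Conditioning successively on the edges outside each annulus, we get
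$$G(L)\le\prod_{k\in\mathcal A}\phi^1_{A_{R_k}}\big((O^*_{R_k})^c\big).\tag{23}$$
The factors are independent. By (21) and duality, the factor of index $k$ is at most $e^{-cW_k}$ with probability at least $c$.

For large $L$,
$$\sum_{k\in\mathcal A}\ell_k+\ell_{n+1}=n+1-k_1\ge\ln L .$$
Since $W_k\ge\frac13\ell_k\ln q$, at least one of $W=\sum_{k\in\mathcal A}W_k$ and $W_{n+1}$ is at least $\frac16\ln q\ln L$.

i) Suppose this holds for $W$. Sum $W_k$ over the indices whose factor in (23) is at most $e^{-cW_k}$. This sum lies in $[0,W]$ and has mean at least $cW$. It is therefore at least $cW/2$ with probability at least $c/2$, and then $G(L)\le e^{-c^2W/2}$.

ii) Suppose it holds for $W_{n+1}$. The law of $\phi$ is self-dual. The dual of (20) then gives $G(L)\le e^{-cW_{n+1}}$ with probability at least $c$.

This proves (1). Since $G\le1$, it also gives $x_0\ge c\ln q$.

### 5.2 Rare samples and higher moments

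Averaging (23), we obtain
$$\overline{G(L)}\le e^{-c|\mathcal A|}.\tag{24}$$

Let $n'$ be the smallest integer with $2^{n'}\ge4L$, so that $n'-n\le C$. Around each of the two spins, require that all edges of the translate of $\Lambda_{2^{k_1+2}}$ are open, and that the translates of $X_{2^k}$ occur for $k_1<k\le n'$. The crossing at each scale joins two consecutive circuits. The last crossing attached to one spin meets the last circuit attached to the other. The two spins are thus connected.

Apply FKG to these events, and Harris' inequality to the increasing disorder events in (20). With $\mathbb P$-probability at least $\frac14c^{2n'}\ge L^{-C}$,
$$G(L)\ge a\prod_{k_1<k\le n'}\big(1-e^{-cW_k}\big)^2,$$
where $a>0$ accounts for the two central boxes and does not depend on $L$.

Each value of $\ell_k$ occurs at most $|\mathcal A|+C$ times in this range. Hence
$$\sum_{k_1<k\le n'}e^{-cW_k}\le(|\mathcal A|+C)\sum_{\ell\ge1}q^{-c2^{\ell/4}}\le Cq^{-c}(|\mathcal A|+1).$$
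By (24), the product is at least a constant times $\big(\overline{G(L)}\big)^{Cq^{-c}}$. After decreasing $c$ and increasing $q_0$, this is (2).

It follows that, for every $p>0$,
$$\overline{G(L)^p}\ge a^pL^{-C}\big(\overline{G(L)}\big)^{p\,q^{-c}}.$$
For $p=1$ and $q^{-c}\le\frac12$ this gives $\overline{G(L)}\ge a^2L^{-2C}$, so that $x_1\le C$. For general $p$ it gives the last inequality in (3). The proof of the theorem is complete. ∎

## 6 Conclusion and summary of the main results

For all sufficiently large finite $q$, the spin correlations of the self-dual random-bond Potts model cannot be described by a single scaling dimension. At every large distance, a fixed fraction of the samples has correlations below $L^{-c\ln q}$, while a polynomially small fraction has correlations above $L^{-Cq^{-c}}$.

The typical dimension thus diverges at least logarithmically with $q$. The average dimension stays bounded, in agreement with the saturation seen in Ref. [12]. The high moments satisfy $\limsup_{p\to\infty}x_p\le q^{-c}x_1$, so the moments of positive order cannot share a common non-zero dimension either. The threshold $q_0$ and the constants in these exponent bounds do not depend on the disorder.

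The proof has two limitations. The value of $q_0$ it produces is very large, so the cases $q=3$ and $q=8$ studied in simulations are not covered. The bounds are also one-sided: we have not shown that the exponents exist as limits, that $x_1>0$, or that $x_0<\infty$.
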